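\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\title{Counting Almost-Complex Curves in $S^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pj}{\mathbb P}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

We compute the virtual number of closed almost-complex curves in the octonionic six-sphere, for every genus and every area. It is given by the coefficients of a ratio of theta functions, together with a contribution from two flat tori. We also show that an arbitrarily small perturbation of the almost-complex structure can leave exactly five closed curves.

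\section{introduction}

The cross product on the imaginary octonions gives their unit sphere a $G_2$-invariant almost-complex structure $J_0$. Its closed almost-complex curves are the links of the associative cones in $\R^7$, and so they govern the conical singularities of associative submanifolds.

These curves are plentiful. They are either isotropic or superconformal \cite{BVW}, and Bryant showed that every compact Riemann surface occurs as a branched curve of the first kind \cite{Bryant}. Tori of the second kind solve an affine Toda equation \cite{BPW} and were given spectral curves by Carberry and Wang \cite{CW}. Already those in a great five-sphere come in families of arbitrarily large dimension \cite{CM}. Nevertheless $c_1(S^6)=0$, so every moduli space has expected dimension zero. Moreover Verbitsky observed that although there is no symplectic form, area is constant on the components of these spaces, which are therefore compact \cite{Verbitsky}. One can thus ask two questions about all the curves at once. What is their virtual number, and which of them survive a perturbation of $J_0$?

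We shall answer both. The maximal torus $T$ of $G_2$ preserves five curves: three great spheres through a common pair of poles, and two flat tori of area $4\pi^2/\sqrt3$. We prove that there are almost-complex structures arbitrarily $C^\infty$-close to $J_0$ whose only closed curves, of any genus and area, are these three spheres and two nearby tori (Theorem~\ref{five}). We then determine the Gromov--Witten invariants of $J_0$, graded by area (Theorem~\ref{main}). They vanish except at the multiples of $4\pi$ and of $4\pi^2/\sqrt3$, so the tori of all other areas cancel in the count, whatever their spectral genus. The genus zero Gopakumar--Vafa numbers in areas $4\pi,8\pi,12\pi,\dots$ are
\[
3,\ -6,\ 14,\ -42,\ 147,\ \dots
\]
and grow exponentially. The invariants are virtual counts, and are preserved by perturbations whose permitted size depends on the genus and area. They do however force actual curves to exist. A generic structure near $J_0$ has at least five curves, and generic perturbations of our five-curve structures have exponentially many embedded spheres (Corollary~\ref{actual} and Proposition~\ref{growth}).

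The three spheres form what Bryan calls a banana configuration. He computed the fibre class Donaldson--Thomas invariants of a projective Calabi--Yau threefold containing twelve of these \cite{Bryan}, and the theta functions in our answer are his. A banana configuration also occurs in the recently discovered integrable complex structure on $S^6$, whose Gromov--Witten invariants come from three special fibres and are computed in \cite{S6}. For $J_0$ there is no fibration and no classification of the curves, and the main task is to show that only five of them matter. The idea that a torus action should concentrate a curve count on the invariant curves is Kontsevich's \cite{Kontsevich}. Our action is not Hamiltonian, and in place of virtual localisation we remove the other curves geometrically, by an equivariant transversality argument. We then transplant neighbourhoods of the survivors into projective threefolds whose invariants are known. The comparison of local contributions with models is in the spirit of Ionel and Parker \cite{IP}.

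\section{enumerative formulation}

Let $J$ be an almost-complex structure on a six-manifold $X$. By a \emph{$J$-curve} we mean the image of a non-constant $J$-holomorphic map from a closed connected Riemann surface. Two $J$-curves with infinitely many common points coincide. Each is the image of an essentially unique \emph{simple} map $u:\Sigma\to X$, for which the set
\[
\Sigma^*=\{z\in\Sigma : du(z)\ne0,\ u^{-1}(u(z))=\{z\}\}
\]
has finite complement \cite[Chapter 2 and Appendix E]{MS}.

Suppose that $X$ is compact with $c_1=0$, and fix a metric. Write $\M_g(J)$ for the space of non-constant stable maps with connected domain of arithmetic genus $g$. If $J_n\to J$ smoothly then any sequence $u_n\in\M_g(J_n)$ of bounded area has a convergent subsequence, along which the areas converge \cite{Gromov}. The virtual fundamental class \cite{LT1,FO,Pardon1} assigns to each compact open subset $Z\subset\M_g(J)$ a rational number $\#Z$. Its construction uses a symplectic form only to ensure compactness, and so applies without one (see for example \cite[\S2]{Savelyev}). We need just the following standard properties.
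\begin{enumerate}
\item[(V1)] $\#$ is additive. If $Z$ consists of regular simple maps with smooth domain then $\#Z$ is their signed number.
\item[(V2)] $\#Z$ depends only on the restriction of $J$ to a neighbourhood of the images of the maps in $Z$.
\item[(V3)] If $J_t$ is a smooth path and $\bigsqcup_tZ_t$ is compact and open in $\bigsqcup_t\M_g(J_t)$, then $\#Z_t$ is constant.
\item[(V4)] If $X$ is a projective threefold and $J$ is tamed by a K\"ahler form, the count of all maps in a class $\beta$ is the algebraic Gromov--Witten invariant $GW_{g,\beta}(X)$ \cite{LT2}.
\end{enumerate}

We write $\R^7=\R\oplus\C^3$ with coordinates $(x,z)$ and let $\omega_0$ be the K\"ahler form of $\C^3$. The cross product and $J_0$ are given by
\[
\varphi=dx\wedge\omega_0+\re\,(dz_1\wedge dz_2\wedge dz_3),\quad
\langle p\times y,y'\rangle=\varphi(p,y,y'),\quad J_0(p)y=p\times y .
\]
The Hermitian form $\omega=p\lrcorner\varphi$ of $S^6$ satisfies $d\omega=3\varphi|_{S^6}$, and this is the real part of a nowhere vanishing $G_2$-invariant $(3,0)$-form. Areas in $S^6$ are always measured in the round metric.

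\begin{lemma}[c.f. \cite{Verbitsky}]
The set $\Lambda_g$ of areas of elements of $\M_g(J_0)$ is closed and countable.
\end{lemma}
\begin{proof}
It is closed by Gromov compactness. For countability it suffices to treat smooth domains. Let the complex structure of the domain vary in an analytic Teichm\"uller slice. The Cauchy--Riemann equation is then real-analytic and Fredholm, so its solutions locally form a finite-dimensional real-analytic set, and nearby solutions are joined by piecewise smooth paths of solutions. Along such a path the area $\int u^*\omega$ has derivative $\int u^*(\dot u\lrcorner d\omega)$, which vanishes because $d\omega$ has type $(3,0)+(0,3)$. Thus area is a locally constant function on a second countable space.
\end{proof}

\begin{definition}
For $A\notin\Lambda_g$, the \emph{virtual number of curves of genus $g$ and area less than $A$} is
\[
\cN_g(A)=\#\{u\in\M_g(J_0):\operatorname{area}(u)<A\}.
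\]
\end{definition}
By compactness, no $J$ sufficiently near $J_0$ has a stable map of genus $g$ and area exactly $A$. Hence by (V3) we may replace $J_0$ in this definition by any nearby $J$.

Let $T$ be the diagonal subgroup of $SU(3)\subset G_2$. It preserves the great spheres $C_i=\{z_j=z_k=0\}$, where $\{i,j,k\}=\{1,2,3\}$, and acts freely on the complement of
\[
B=C_1\cup C_2\cup C_3 .
\]
These spheres are $J_0$-curves, as are the two orbits
\[
O_\pm=\{x=0,\ z_1z_2z_3=\pm3^{-3/2}\},\qquad
\operatorname{area}(O_\pm)=A_0:=4\pi^2/\sqrt3
\]
(c.f. \cite{RS}). Whenever $T$ acts freely on a manifold $W$ preserving $J$, we write $\pr:W\to W/T$ for the projection, regard $\xi\in\ft$ as a vector field, and set
\[
v_\xi=\pr_*(J\xi).
\]
For any $\xi\ne0$, the zeros of $v_\xi$ are precisely the orbits which are $J$-curves.

\begin{lemma}\label{orbits}
If $J$ is $T$-invariant and sufficiently $C^1$-close to $J_0$, then exactly two orbits in $S^6\setminus B$ are $J$-curves. They tend to $O_\pm$ as $J\to J_0$, and each is a non-degenerate zero of $v_\xi$ of index $+1$.
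\end{lemma}
\begin{proof}
Put $r_j=|z_j|^2$ and $w=z_1z_2z_3$. The elements of $\ft$ are the fields $\xi_a=(0,(ia_jz_j))$ with $\sum a_j=0$. For $a=(1,-1,0)$ and $b=(0,1,-1)$ we have $\omega(\xi_a,\xi_b)=-3\re w$ and $|\xi_a\wedge\xi_b|^2=\sum_{i<j}r_ir_j$. The K\"ahler angle $\theta$ of an orbit therefore satisfies
\[
\cos^2\theta=\frac{9(\re w)^2}{\sum_{i<j}r_ir_j}\le\frac{9r_1r_2r_3}{\sum_{i<j}r_ir_j}\le\min\Big\{\sum r_j,\ 9\min r_j\Big\}.
\]
This tends to zero near $B$ and equals one only on $O_\pm$. Any orbit which is a $J$-curve is thus close to $O_\pm$.

With $c=(a_3-a_2,a_1-a_3,a_2-a_1)$, the flow of $J_0\xi_a$ is
\[
\dot x=\sum a_jr_j,\qquad \dot z_1=-a_1xz_1-ic_1\overline{z_2z_3}\quad\text{and cyclically.}
\]
In terms of $x$, $y=\im w$ and $\rho_j=r_j-\frac13$, its linearisation on the quotient at $O_\pm$ is
\[
\dot x=a\cdot\rho,\qquad \dot y=\tfrac13\,c\cdot\rho,\qquad \dot\rho=-\tfrac23xa-2yc,\qquad \textstyle\sum\rho_j=0 .
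\]
Since $a\perp c$, the eigenvalues are $\pm i\sqrt{2/3}\,|a|$ and $\pm i\sqrt{2/3}\,|c|$. The determinant is positive, and the implicit function theorem completes the proof.
\end{proof}

\section{Curves for generic invariant structures}

The curves not preserved by $T$ move in families, whereas their expected dimension is zero. We show that a generic invariant structure consequently has none. As this will be needed in three different manifolds, we work in the following setting.

Let $T$ act effectively on a connected six-manifold $X$, not necessarily compact, preserving an almost-complex structure $J_*$ and a nowhere vanishing $(3,0)$-form. Let $W$ be a relatively compact invariant open set on which the action is free. Choose a sequence $\Theta_n$ which is $C^\infty$-dense among the invariant $J_*$-antilinear endomorphisms of $TX$ with compact support in $W$. We let $\cJ$ be a small ball in the Banach space of sequences $(c_n)$ with norm $\sum|c_n|(1+\|\Theta_n\|_{C^n})$, and regard its points as the structures
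\[
J=e^{\Theta}J_*e^{-\Theta},\qquad \Theta=\sum c_n\Theta_n .
\]
These are smooth and invariant, agree with $J_*$ outside $W$, and tend smoothly to $J_*$ as the norm tends to zero. Each has an invariant nowhere vanishing $(3,0)$-form, obtained by projecting the given one. Every invariant $J$-antilinear endomorphism with compact support in $W$ is a smooth limit of tangent vectors to $\cJ$ at $J$.

Fix a basis $\xi_1,\xi_2$ of $\ft$ and write $v_a=v_{\xi_a}$. At each point of $W/T$ the vectors $v_1,v_2$ either both vanish or are independent.

\begin{lemma}\label{planes}
For $J$ in a residual subset of $\cJ$ the zeros of $v_1$ are isolated, and away from them the plane field $\langle v_1,v_2\rangle$ has no integral surface, even locally.
\end{lemma}
\begin{proof}
Varying $J$ varies $v_1$ arbitrarily, so parametric transversality gives the first claim. Where $v_1\ne0$ the fields $\xi_1,\xi_2$ are independent over $\C$, and so we can vary the $2$-jets of both $v_1$ and $v_2$ arbitrarily. At a point of an integral surface,
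\[
[v_1,v_2],\ \ [v_1,[v_1,v_2]],\ \ [v_2,[v_1,v_2]]\ \in\ \langle v_1,v_2\rangle .
\]
These are six independent conditions on the $2$-jets. Indeed in coordinates with $v_1=\partial_1$ and $v_2(0)=\partial_2$, the three brackets at the origin are successively controlled by the coefficients of $x_1$, $x_1^2$ and $x_1x_2$ in $v_2$. Since $W/T$ has dimension four, generically the conditions hold nowhere.
\end{proof}

Now let $u:\Sigma\to X$ be a simple map whose image $C$ meets $W$ and is not an orbit. Then $C$ contains no two-dimensional orbit, so its stabiliser $H\subset T$ has dimension at most one. This group acts effectively and holomorphically on $\Sigma$, and $u$ is equivariant. The next lemma plays the role that injective points play in ordinary transversality.

\begin{lemma}\label{good}
If $J$ is as in Lemma~\ref{planes}, there is a non-empty open set of points $z\in\Sigma^*$ with $u(z)\in W$ and $u^{-1}(T\cdot u(z))=H\cdot z$.
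\end{lemma}
\begin{proof}
Suppose first that $H$ has Lie algebra $\R\xi\neq0$, and take any $z\in\Sigma^*\cap u^{-1}(W)$. If $u(z')=t\cdot u(z)$ then both $C$ and $tC$ contain the local orbit of this point under the commuting fields $\xi$ and $J\xi$. Hence $tC=C$, so $t\in H$ and $z'=tz$.

From now on $H$ is finite. We claim that $\bar u=\pr\circ\,u$, defined on $u^{-1}(W)$, has rank two somewhere. It is not locally constant, as $C$ is not an orbit. If the claim fails, $\bar u$ therefore maps some disc $D\subset\Sigma^*$ submersively onto an embedded arc $\gamma$. On the three-manifold $P=\pr^{-1}(\gamma)$ the invariant field of complex lines $TP\cap JTP$ is tangent to the translates of $u(D)$, and so defines a foliation. The leaf $L$ containing $u(D)$ lies in $C$ by unique continuation \cite[Lemma 2.4.3]{MS}. Over $s\in\gamma$ the line field meets $\ft$ in a real line $\ell_s$, and the part of $L$ over $s$ is preserved by $\exp\ell_s$. Since $C$ is closed and contains no two-dimensional orbit, every $\ell_s$ is rational. By continuity $\ell_s$ is constant, so a circle preserves $L$ and hence $C$. This contradicts the finiteness of $H$.

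Choose then an open disc $D\subset\Sigma^*$ which $\bar u$ embeds as a surface $S$, and let $K$ be the compact set $\Sigma\setminus H\cdot D$. The points $z\in D$ for which $T\cdot u(z)$ misses $u(K)$ form an open set and have the required property. Suppose that there are none, so that $S\subset\bar u(K\cap u^{-1}W)$.

Compose $\bar u$ with a retraction onto $S$ of a tubular neighbourhood of $S$, and let $s_0$ be a regular value of the resulting map $f$. The set $K\cap\bar u^{-1}(s_0)$ is compact and discrete. Let $h_1,\dots,h_m$ be the local inverses of $f$ at its points. By compactness, a neighbourhood of $s_0$ in $S$ is covered by the relatively closed sets
\[
\{s: h_i(s)\in K,\ \bar u(h_i(s))=s\},
\]
and so one of these contains a disc $S'$. We obtain discs $D'\subset D$ and $D''\subset K$, both mapped diffeomorphically onto $S'$ by $\bar u$.

The translates of $u(D')$ and those of $u(D'')$ are two foliations of the four-manifold $\pr^{-1}(S')$, and both have complex tangent lines. If these lines differ somewhere, then on an open set they span the tangent space, which is consequently $J$-invariant. There $v_1$ and $v_2$ are tangent to $S'$, contrary to Lemma~\ref{planes}. So the foliations agree and $u(D'')=t\cdot u(D')$ for some $t\in T$. But then $t\in H$ and $D''=tD'\subset H\cdot D$, contradicting $D''\subset K$.
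\end{proof}

Let $D_u^H$ be the linearised Cauchy--Riemann operator acting on $H$-invariant sections of $u^*TX$, and $\bar\partial^H$ the corresponding operator for $T\Sigma$. The expected dimension of the space of $H$-invariant curves near $C$ is the difference of real indices
\[
\iota(u)=\ind D_u^H-\ind\bar\partial^H .
\]

\begin{lemma}\label{index}
We have $\iota(u)\le0$.
\end{lemma}
\begin{proof}
We may replace $D_u$ by its complex-linear part. This makes $E=u^*TX$ an equivariant holomorphic bundle whose determinant has a nowhere vanishing invariant smooth section. Since $T$ acts effectively and $X$ is connected, a non-trivial element of $H$ which fixes a point of $\Sigma$ acts non-trivially on the fibre there.

Suppose $H$ is finite, and that $\Sigma/H$ has genus $g'$ and $n$ branch points. Over the $b$th of these, take the generator of the isotropy group which rotates $\Sigma$ through $2\pi/m$. It acts on $E$ with eigenvalues $e^{2\pi ik_j/m}$, where $0\le k_j<m$, and by the above $\alpha_b=\sum_jk_j/m$ is a positive integer. Invariant sections have components $z^{k_j}f_j(z^m)$, and so form a bundle of degree $-\sum\alpha_b$ on $\Sigma/H$. The Riemann--Roch theorem gives
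\[
\tfrac12\iota(u)=\Big(3-3g'-\sum\alpha_b\Big)-(3-3g'-n)\le0 .
\]

If $\dim H=1$ then $\Sigma$ is a torus or a sphere. On a torus $H$ acts by translations, and both operators reduce to ordinary differential operators on the circle $\Sigma/H$, of index zero. On a sphere $H$ is the circle $z\mapsto e^{i\theta}z$ and $E$ is a sum of three equivariant line bundles. Let their weights be $a_j$ at $0$ and $b_j$ at $\infty$. The invariant Euler characteristic of such a line bundle is $1$ if $a_j\ge0\ge b_j$, is $-1$ if $a_j<0<b_j$, and is otherwise zero. Thus
\[
\tfrac12\iota(u)=|\{j:a_j\ge0\}|-|\{j:b_j>0\}|-1 .
\]
Each triple of weights is non-zero and has sum zero. The first term is therefore at most two and the second at least one.
\end{proof}

\begin{theorem}\label{generic}
For $J$ in a residual subset of $\cJ$, every $J$-curve which meets $W$ is an orbit of $T$.
\end{theorem}
\begin{proof}
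Fix a closed subgroup $H\ne T$, a closed surface $\Sigma$ with an effective $H$-action, and a Teichm\"uller slice $\mathcal T$ of invariant complex structures, of dimension $\dim_\R H^1(T\Sigma)^H$. Countably many such choices account for all curves. Consider the triples $(J,j,u)$ with $J\in\cJ$, $j\in\mathcal T$ and $u$ equivariant and $(j,J)$-holomorphic. Those at which the linearisation in all three variables maps onto the invariant $(0,1)$-forms make up a separable Banach manifold, whose projection to $\cJ$ is Fredholm. By the Sard--Smale theorem, a residual set of $J$ satisfy Lemma~\ref{planes} and are regular values of all these projections.

Take such a $J$, and suppose that $u$ parameterises a curve with stabiliser $H$ which meets $W$ and is not an orbit. We show that the linearisation at $(J,j,u)$ is onto. Otherwise its image is annihilated by an invariant form $\eta\ne0$. Averaging over $H$ shows that $D_u^*\eta=0$, so $\eta$ is smooth and vanishes on no open set. Choose $z$ as in Lemma~\ref{good} with $\eta(z)\ne0$, and an antilinear endomorphism $\Theta$ at $u(z)$ with $\langle\eta,\Theta\circ du\circ j\rangle>0$ at $z$. Extend $\Theta$ invariantly and cut it off close to the orbit $T\cdot u(z)$. The preimage of its support is then a small neighbourhood of $H\cdot z$, and so $\int\langle\eta,\Theta\circ du\circ j\rangle>0$. Approximating $\Theta$ by tangent vectors to $\cJ$ gives a contradiction.

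Since $J$ is a regular value, the linearisation in $(j,u)$ alone is onto, and its kernel has dimension $\ind D_u^H+\dim\mathcal T$. This kernel contains $du(H^0(T\Sigma)^H)$ and the fields $\xi\circ u$ for $\xi\in\ft$. These two subspaces intersect in the Lie algebra of $H$. Hence $\iota(u)\ge2-\dim H>0$, contradicting Lemma~\ref{index}.
\end{proof}

\begin{theorem}\label{five}
Every $C^\infty$-neighbourhood of $J_0$ contains a $T$-invariant almost-complex structure $J'$, equal to $J_0$ along $B$, which has exactly five closed curves. They are the spheres $C_1,C_2,C_3$ and two orbits $O'_\pm$ close to $O_\pm$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{generic} with $X=S^6$ and $W=S^6\setminus B$. The curves which miss $W$ are the $C_i$, and those which meet it are given by Lemma~\ref{orbits}.
\end{proof}

\section{Contributions of the Five Curves}

Fix $J'$ as in Theorem~\ref{five}. For a non-zero triple $\bd=(d_1,d_2,d_3)$ of non-negative integers, let $\M_{g,\bd}\subset\M_g(J')$ consist of the maps into $B$ which have degree $d_i$ over $C_i$. Let $\M_{g,k}^{\pm}$ consist of the maps of degree $k$ onto $O'_\pm$. These sets are compact and open, and they partition $\M_g(J')$. We now compute their virtual counts.

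Write
\[
|\bd|=d_1+d_2+d_3,\qquad \|\bd\|=2d_1d_2+2d_2d_3+2d_3d_1-d_1^2-d_2^2-d_3^2 .
\]
Define integers $n_g(a)$, which vanish for $a<-1$, by
\begin{multline}\label{product}
\sum_{a,g}n_g(a)\,(y+2+y^{-1})^gQ^{a+1}\\
=\prod_{m\ge1}\frac{(1+yQ^{2m-1})(1+y^{-1}Q^{2m-1})(1-Q^{2m})}{(1+yQ^{4m})^2(1+y^{-1}Q^{4m})^2(1-Q^{4m})^2},
\end{multline}
and rational numbers $N_{g,\bd}$ by the Gopakumar--Vafa formula
\begin{equation}\label{GV}
\sum_{g,\bd}N_{g,\bd}\,\lambda^{2g-2}q^{\bd}=\sum_{g,\bd}\sum_{k\ge1}\frac{n_g(\|\bd\|)}{k}\Big(2\sin\frac{k\lambda}2\Big)^{2g-2}q^{k\bd}.
\end{equation}

Let $R\to\Pj^1$ be a generic rational elliptic surface. The \emph{banana manifold} $Y$ is the blow-up of $R\times_{\Pj^1}R$ along the diagonal. It is a projective Calabi--Yau threefold, and $\pi:Y\to\Pj^1$ is a fibration by abelian surfaces with twelve singular fibres. Each of these is singular along three rational curves, which represent a basis $\beta_1,\beta_2,\beta_3$ of $\ker\pi_*\subset H_2(Y,\Z)$ \cite{Bryan}. The basis is the same for all twelve fibres, as one sees by intersecting with the diagonal and the pull-backs of a section from the two factors. Put $\beta_\bd=\sum d_i\beta_i$. Bryan \cite[\S1.2]{Bryan} proves that the Gopakumar--Vafa invariants of $\beta_\bd$, defined through Donaldson--Thomas theory, are $12n_g(\|\bd\|)$. By the correspondence between Donaldson--Thomas and Gromov--Witten invariants of projective Calabi--Yau threefolds \cite{Bridgeland,Pardon2}, this says that
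\begin{equation}\label{bryan}
GW_{g,\beta_\bd}(Y)=12N_{g,\bd}.
\end{equation}

We need the local symmetries of $Y$. Over a disc of regular values, the period lattice trivialises $Y$ as a product with fibre $\R^4/\Z^4$. Its complex structure is then $I=i\oplus I_t$, where $I_t$ is a linear complex structure depending on the base point. Translations preserve both $I$ and the holomorphic volume form. Over a disc containing just one critical value, translation along the vanishing cycle is a holomorphic circle action on $R$. The two factors thus give an action of $T$ on the fibre product, which lifts to its small resolution $Y$. This action is free away from the singular locus $B'$ of the central fibre.

Near its node the fibre product is $x_1y_1=x_2y_2$, where $x_i$ has weight $w_i$ and $y_i$ has weight $-w_i$. The resolution has charts $(x_1,x_2,s)$ and $(y_1,y_2,s^{-1})$, where $s=y_2/x_1=y_1/x_2$ has weight $w_3=-w_1-w_2$. So $B'$ consists of three spheres $C'_i$ joining a fixed point with weights $w_1,w_2,w_3$ to one with weights $-w_1,-w_2,-w_3$, and $C_i'$ is tangent to the directions of weight $\pm w_i$. The same description applies to $B\subset S^6$, since $J_0=\pm i$ at the poles $x=\pm1$.

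\begin{lemma}\label{germ}
For every $\varepsilon>0$ there is an equivariant diffeomorphism $\Psi$ from a neighbourhood of $B$ to one of $B'$, taking $C_i$ to $C_i'$, such that $|\Psi_*J'-I|<\varepsilon$ along $B'$.
\end{lemma}
\begin{proof}
Choose equivariant biholomorphisms $C_i\to C_i'$. At each pole their differentials combine to give an equivariant complex-linear isomorphism $L$ of tangent spaces. The circle $\ker w_i$ splits the normal bundle of $C_i$ into two line bundles, whose weights at the two poles are $(w_j,-w_k)$ and $(w_k,-w_j)$. The same holds for $C'_i$. An equivariant line bundle on the sphere is determined by these weights, so the normal bundles are isomorphic. After multiplying by invariant $\C^*$-valued functions, the isomorphism agrees with $L$ at both poles. The exponential maps of invariant Hermitian metrics now give equivariant diffeomorphisms $\Psi_i$ between neighbourhoods of $C_i$ and $C_i'$, with $d\Psi_i$ complex-linear along $C_i$.

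In linearising charts at a pole, $\Psi_i=L+O(|z|^2)$. Replace it by $L+\chi(|z|/\delta)(\Psi_i-L)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. This changes $d\Psi_i$ by $O(\delta)$. The three maps now agree near the poles, and so they patch together near $B$. For small $\delta$ the result is injective on $B$ and has invertible differential there, and hence is a diffeomorphism on a neighbourhood.
\end{proof}

Such a map allows us to \emph{transplant} $J'$. Near $B'$ we have $\Psi_*J'=e^\Theta Ie^{-\Theta}$ for a small invariant $I$-antilinear $\Theta$. Multiplying $\Theta$ by an invariant cut-off function gives an invariant structure which equals $\Psi_*J'$ near $B'$, equals $I$ further away, and is everywhere $C^0$-close to $I$. Any structure $C^0$-close to $I$ is tamed by a fixed K\"ahler form, and the $(3,0)$-part of the volume form with respect to it is nowhere zero. Both (V4) and Theorem~\ref{generic} will therefore apply.

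\begin{proposition}\label{banana}
$\#\M_{g,\bd}=N_{g,\bd}$.
\end{proposition}
\begin{proof}
Choose a graph $\Gamma\subset\Pj^1$ which avoids the critical values and cuts $\Pj^1$ into twelve open discs $\Delta_l$, each containing one critical value and having an embedded closed disc as its closure. We first clear the fibres over $\Gamma$ of curves. A curve in a complex two-torus represents a non-zero class $\gamma\in H_2(\R^4/\Z^4,\Z)$ on which the holomorphic two-form has period zero. For each $\gamma$ this condition defines a complex hypersurface in the space of linear complex structures. Since $\Gamma$ is one-dimensional, a small generic change of $I_t$, supported near $\Gamma$, avoids all of these countably many hypersurfaces for every $t\in\Gamma$. The new structure is still translation invariant.

Next transplant $J'$ to each of the twelve configurations $B'_l$. Let $K_l$ be a compact invariant neighbourhood of $B'_l$, near which the structure is a copy of $J'$ on a neighbourhood of $B$ disjoint from $O'_\pm$. For each $l$ apply Theorem~\ref{generic} over a disc slightly larger than $\Delta_l$, with $W=\pi^{-1}(\Delta_l)\setminus K_l$. The twelve perturbations vanish outside disjoint open sets, and combine to give a tamed structure $J$ on $Y$.

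The fibres over $\Gamma$ are almost-complex submanifolds of real codimension two which contain no $J$-curve. By positivity of intersections, a $J$-curve has non-negative degree over $\Pj^1$, and if the degree is zero then it misses $\pi^{-1}(\Gamma)$. A stable map of class $\beta_\bd$ therefore lies over a single $\Delta_l$. The image of each non-constant component is an orbit or is contained in $K_l$. An orbit can be deformed to a fixed point, so it has zero symplectic area and is not a $J$-curve. The only curves in $K_l$ are the three spheres. The moduli space in class $\beta_\bd$ thus consists of twelve copies of $\M_{g,\bd}$, and the result follows from (V1), (V2), (V4) and \eqref{bryan}.
\end{proof}

\begin{proposition}\label{torus}
Let $\sigma(k)$ be the sum of the divisors of $k$. Then $\#\M^\pm_{1,k}=\sigma(k)/k$, and $\#\M^\pm_{g,k}=0$ for $g\ne1$.
\end{proposition}
\begin{proof}
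Fix one of the two orbits $O'$, and let $E$ be the group $T$ with the complex structure of $O'$. Let $S$ be a projective K3 surface, with $T$ acting on the first factor of $E\times S$. Using a slice tangent to a complex complement of $TO'$, we can embed a neighbourhood of $O'$ equivariantly around any fibre $E\times\{s\}$, with complex-linear differential along $O'$. Transplant $J'$ in this way at $24$ points $s_l$, and call the result $J_1$.

Fix $\xi\ne0$. The field $v_\xi$ of $J_1$ on $S$ is $C^0$-small, and by Lemma~\ref{orbits} it has a zero of index $+1$ at each $s_l$. Since $S$ has Euler characteristic $24$, Hopf's theorem gives a field $v$ which agrees with $v_\xi$ near these points and has no other zeros. Multiplying by a positive function, equal to one very near the $s_l$, we may take $v$ to be $C^0$-small. Let $\alpha$ be the invariant one-form which vanishes on $TS$ and has $\alpha(\xi)=0$ and $\alpha(J_1\xi)=1$. Conjugating $J_1$ by $1+(v-v_\xi)\otimes\alpha$ gives an invariant structure which is unchanged near the $24$ tori, is still $C^0$-close to the product, and has $v$ as its vector field.

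Now apply Theorem~\ref{generic} to the complement $W$ of small closed invariant neighbourhoods of these tori. As $v$ has no zero on $\overline W/T$, we obtain a tamed structure whose only curves are the $24$ copies of $O'$. Hence
\[
24\,\#\M^\pm_{g,k}=GW_{g,k[E]}(E\times S).
\]
The algebraic moduli space on the right is $\M_g(E,k)\times S$. The invariant is the integral of $e(\mathbb E^*\otimes TS)$ over $[\M_g(E,k)]^{\rm vir}\times[S]$, where $\mathbb E$ is the Hodge bundle. For $g=0$ the space is empty. For $g=1$ there are $\sigma(k)$ unramified covers, each with $k$ automorphisms, and we obtain $24\sigma(k)/k$. For $g\ge2$ the group $E$ acts on $\M_g(E,k)$ with finite stabilisers. The virtual class and $\mathbb E$ are pulled back from the quotient, and the integral vanishes as in \cite{Pandharipande}.
\end{proof}

\begin{theorem}\label{main}
For every $g\ge0$ and $A\notin\Lambda_g$, the virtual number of almost-complex curves in the octonionic six-sphere of genus $g$ and area less than $A$ is
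\[
\cN_g(A)=\sum_{0<4\pi|\bd|<A}N_{g,\bd}\ +\ \delta_{g,1}\sum_{0<kA_0<A}\frac{2\sigma(k)}k ,
\]
where $A_0=4\pi^2/\sqrt3$ and the $N_{g,\bd}$ are given by \eqref{product} and \eqref{GV}.
\end{theorem}
\begin{proof}
Take $J'$ so close to $J_0$ that it computes $\cN_g(A)$. The maps in $\M_{g,\bd}$ have area $4\pi|\bd|$ and those in $\M^\pm_{g,k}$ have area $k\operatorname{area}(O'_\pm)$. The latter contribute only if $g=1$. In that case $A$ is not a multiple of $A_0$, so for $J'$ sufficiently close to $J_0$ their area is less than $A$ exactly when $kA_0<A$. Now add the contributions given by Propositions~\ref{banana} and~\ref{torus}.
\end{proof}

In area $4\pi d$ the Gopakumar--Vafa numbers of $S^6$ are thus $n_{g,d}=\sum_{|\bd|=d}n_g(\|\bd\|)$. The first few are as follows.
\[
\begin{array}{c|rrrrr}
 & d=1&2&3&4&5\\ \hline
g=0&3&-6&14&-42&147\\
1&0&3&-6&33&-156\\
2&0&0&1&-6&54\\
3&0&0&0&0&-6
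\end{array}
\]
The first entry is the Euler characteristic of the space $G_2/SO(4)$ of associative planes.

We call $J$ \emph{generic} if its simple curves are regular, embedded and mutually disjoint. Such structures form a residual set (see \cite[\S1]{IP}).

\begin{corollary}\label{actual}
\begin{enumerate}
\item Every $J$ sufficiently close to $J_0$ has a sphere of area near $4\pi$ and a torus of area near $A_0$. If $J$ is generic then their signed numbers are $3$ and $2$, so $J$ has at least five curves.
\item Let $\gcd(d_1,d_2,d_3)=1$. For every generic $J$ sufficiently close to $J'$, the signed number of embedded spheres near $B$, of degree $\bd$ and area near $4\pi|\bd|$, is $n_0(\|\bd\|)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), take small intervals about $4\pi$ and about $A_0\in(6\pi,8\pi)$, with endpoints outside $\Lambda_0\cup\Lambda_1$. By Theorem~\ref{main} the maps of genus zero with area in the first have count $3$, and those of genus one with area in the second have count $2$. A $J_0$-curve is minimal, so its area is at least $4\pi$, and is a multiple of $2\pi$ if it is a sphere \cite{Calabi}. For $J_0$, each of these maps therefore has a single non-constant component, which is simple and carries all the genus. By stability there is no other component. Being simple with smooth domain is an open condition, so the same holds for nearby $J$, and (V1) applies.

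For (2), take a neighbourhood $U$ of $B$ which deformation retracts onto it. By Gromov compactness and (V3), for $J$ near $J'$ the genus zero maps into $U$ of class $\bd\in H_2(U)$ and area less than $4\pi|\bd|+1$ have count $N_{0,\bd}=n_0(\|\bd\|)$. If $J$ is generic, the image of such a map is a single embedded sphere. The map has degree one because $\bd$ is primitive, and by stability it has no constant components. Again (V1) applies.
\end{proof}

Finally we compute the rate at which these numbers grow.

\begin{proposition}\label{growth}
The number $n_{0,d}$ is non-zero with sign $(-1)^{d+1}$, and
\[
\lim_{d\to\infty}\frac{\log|n_{0,d}|}{d}=\frac{\pi}{\sqrt3}.
\]
The same limit is obtained if the sum defining $n_{0,d}$ is restricted to primitive $\bd$.
\end{proposition}
\begin{proof}
At $y=-1$ the triple product identity turns \eqref{product} into
\[
\sum_an_0(a)Q^{a+1}=\sum_{k\in\Z}(-1)^kQ^{k^2}\prod_{m\ge1}(1-Q^{4m})^{-6}.
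\]
Let $p_6(m)$ be the number of six-coloured partitions of $m$, taken to be zero unless $m$ is a non-negative integer. Then
\[
n_0(a)=(-1)^{a+1}\sum_{k\in\Z}p_6\Big(\frac{a+1-k^2}4\Big).
\]
Since $\|\bd\|=4d_1d_2-(d_1+d_2-d_3)^2\equiv-d^2\pmod4$, all non-zero terms of $n_{0,d}$ have sign $(-1)^{d+1}$. The Hardy--Ramanujan estimate $\log p_6(m)\sim2\pi\sqrt m$ gives $\log|n_0(a)|\sim\pi\sqrt a$ for $a\equiv0,-1\pmod4$. There are $O(d^2)$ triples with $|\bd|=d$, and each has $\|\bd\|\le d^2/3$. One of them has the form $(m,m,m+1)$, $(m,m+1,m+1)$ or $(m-1,m,m+1)$. This triple is primitive, contributes a non-zero term, and has $\|\bd\|\ge d^2/3-4$. The result follows.
\end{proof}

\begin{thebibliography}{BVW94}

\bibitem[BPW95]{BPW} J. Bolton, F. Pedit and L. Woodward, \emph{Minimal surfaces and the affine Toda field model}, J. Reine Angew. Math. 459 (1995), 119--150.

\bibitem[BVW94]{BVW} J. Bolton, L. Vrancken and L. Woodward, \emph{On almost complex curves in the nearly K\"ahler 6-sphere}, Quart. J. Math. Oxford 45 (1994), 407--427.

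\bibitem[Bri11]{Bridgeland} T. Bridgeland, \emph{Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. 24 (2011), 969--998.

\bibitem[Bry21]{Bryan} J. Bryan, \emph{The Donaldson--Thomas partition function of the banana manifold}, with an appendix coauthored with S. Pietromonaco, Algebr. Geom. 8 (2021), 133--170; arXiv:1902.08695.

\bibitem[Bry82]{Bryant} R. Bryant, \emph{Submanifolds and special structures on the octonians}, J. Differential Geom. 17 (1982), 185--232.

\bibitem[Cal67]{Calabi} E. Calabi, \emph{Minimal immersions of surfaces in Euclidean spheres}, J. Differential Geom. 1 (1967), 111--125.

\bibitem[CM04]{CM} E. Carberry and I. McIntosh, \emph{Minimal Lagrangian 2-tori in $\mathbb{CP}^2$ come in real families of every dimension}, J. London Math. Soc. 69 (2004), 531--544.

\bibitem[CW08]{CW} E. Carberry and E. Wang, \emph{Spectral curves for almost-complex tori in $S^6$}, arXiv:0805.3732.

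\bibitem[FO99]{FO} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999), 933--1048.

\bibitem[Gro85]{Gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem[GWS26]{S6} \emph{The complete Gromov--Witten partition function of $S^6$}, arXiv:2612.19457.

\bibitem[IP18]{IP} E.-N. Ionel and T. Parker, \emph{The Gopakumar--Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018), 1--64.

\bibitem[Kon95]{Kontsevich} M. Kontsevich, \emph{Enumeration of rational curves via torus actions}, in The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995, 335--368.

\bibitem[LT98]{LT1} J. Li and G. Tian, \emph{Virtual moduli cycles and Gromov--Witten invariants of general symplectic manifolds}, in Topics in symplectic 4-manifolds, International Press, 1998, 47--83.

\bibitem[LT99]{LT2} J. Li and G. Tian, \emph{Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. 3 (1999), 689--728.

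\bibitem[MS12]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

\bibitem[Pan99]{Pandharipande} R. Pandharipande, \emph{Hodge integrals and degenerate contributions}, Comm. Math. Phys. 208 (1999), 489--506.

\bibitem[Par16]{Pardon1} J. Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016), 779--1034.

\bibitem[Par23]{Pardon2} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem[RS19]{RS} G. Russo and A. Swann, \emph{Nearly K\"ahler six-manifolds with two-torus symmetry}, J. Geom. Phys. 138 (2019), 144--153.

\bibitem[Sav16]{Savelyev} Y. Savelyev, \emph{Gromov--Witten theory of a locally conformally symplectic manifold}, arXiv:1609.08991.

\bibitem[Ver13]{Verbitsky} M. Verbitsky, \emph{Pseudoholomorphic curves on nearly K\"ahler manifolds}, Comm. Math. Phys. 324 (2013), 173--177.

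\end{thebibliography}
\end{document}
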